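\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ob}{\overline{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}

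\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{example}[definition]{Example}
\newtheorem{question}[definition]{Question}

\title{Normalized traces and duality for $p$-adic Lie extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11F80; 11S15; 11S20; 11S23; 11S25; 46S10}

\begin{document}

\begin{abstract}
Tate's normalized traces govern the completion of a ramified $\Zp$-extension of a $p$-adic field. They are known not to exist for Lubin--Tate towers of higher dimension. We show that they exist for every infinitely ramified $p$-adic Lie extension $M/K$ of dimension $d$ if one looks for them in cohomological degree $d-1$, and that they make the completion of $M$ self-dual among all Banach representations of $\Gal(M/K)$.

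Behind this lies a local duality theorem with coefficients in the integers of $\Cp$. It holds for all $p$-adic fields and all torsion Galois modules, up to a power of $p$ whose exponent is an absolute constant. We deduce that the dual of $o_M$ is isogenous to its own Iwasawa adjoint. We also determine the cohomology of the ring of integers of an arbitrary finite Galois extension in each positive degree, up to bounded exponent, and we compute the extension groups of $\Cp$ by $\Cp$ in the category of Banach representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $K$ be a finite extension of $\Qp$. Let $M/K$ be an infinitely ramified Galois extension whose group $\Gamma$ is a $p$-adic Lie group of dimension $d$, and let $\hM$ be the completion of $M$. When $\Gamma=\Zp$, Tate \cite{Tate} proved that the normalized trace $M\to K$ extends continuously to $\hM$. This fact underlies Sen theory and the Tate--Sen method \cite{Sen80,BC}.

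In their study of bounded functions on the character variety, Ardakov and Berger \cite{AB} were led to the Galois module $\hM$ for a Lubin--Tate tower over $L=\mathbb{Q}_{p^2}$. They identified its dual by means of the Katz isomorphism, and they showed that their main question amounts to finding its equivariant endomorphisms. That question has since been answered, by Colovi\'c \cite{Col} for every $L$ and by Berger, Sprang and Steingart \cite{BSS} for quadratic $L$.

Two other results of \cite[\S 5]{AB} are negative. Extending work of Fourquaux \cite{Fou1}, the authors show that this tower has no normalized traces. In reply to a question of Perrin-Riou, they show that the dual of $o_M$ is not free of rank one over the Iwasawa algebra. This raises the following problem, which is the subject of the present paper.

\begin{question}
What replaces Tate's traces when $d\geq 2$, and how is the Galois module $\hM$ related to its dual?
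\end{question}

\subsection{Normalized traces}
All Banach representations below are over $\Qp$, and their $\Ext$ groups are Yoneda groups in the category of all Banach representations. Our first main result is the following.

\begin{theorem}\label{introtrace}
Assume that we are in one of these two cases:
\begin{enumerate}
\item[(a)] $M/K$ is an infinitely ramified $p$-adic Lie extension of dimension $d$, and $\delta=\det\Ad$;
\item[(b)] $M=\Qpbar$, $d=2$, and $\delta$ is the cyclotomic character.
\end{enumerate}
Let $\Gamma=\Gal(M/K)$. There is a class $\tr_M\in\Ext^{d-1}_\Gamma(\hM,\Qp(\delta))$ such that, for every Banach representation $X$ of $\Gamma$ and every $i\in\mathbb{Z}$, the multiplication of $\hM$ followed by $\tr_M$ induces an isomorphism
\[ \Ext^i_\Gamma(X,\hM)\xrightarrow{\ \sim\ }\Ext^{i+d-1}_\Gamma(X\hot\hM,\Qp(\delta)). \]
Both sides are zero unless $i\in\{0,1\}$.
\end{theorem}

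Thus the ``bilinear form'' $\tr_M(xy)$ is perfect. If $\Gamma=\Zp$, then $\tr_M$ is Tate's trace followed by a linear form on $K$. In case (b), it is a multiple of the class of the fundamental exact sequence $0\to\Qp(1)\to(\mathbf{B}_{\mathrm{cris}}^+)^{\varphi=p}\to\Cp\to 0$. If $d\geq 2$, the case $i=1-d$ says that $\hM$ has no nonzero invariant continuous pairing with any Banach representation, which accounts for the absence of traces in degree $0$.

The theorem is proved in \S\ref{sectrace}. Tate's traces are useful because they are uniformly bounded along the tower, and Corollary \ref{layers} gives the corresponding uniformity for $\tr_M$.

For finite dimensional $X$, the theorem can be deduced from Sen theory together with the duality theorems of Lazard and Tate; in case (b) see also Fontaine \cite{Fon}. Its content lies in allowing every $X$, for instance $\hM$ itself or the continuous functions on $\Gamma$. It may be viewed as a computation of the derived contragredient of $\hM$, in the spirit of Kohlhaase's smooth duality \cite{Koh}. Case (b) parallels the duality for Banach--Colmez spaces, which is formulated with sheaves on perfectoid spaces \cite{ALB}.

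\subsection{Local duality with coefficients in the integers of $\Cp$}
Let $\mm$ be the maximal ideal of the ring of integers $\ob$ of $\Qpbar$, and let $G_K=\Gal(\Qpbar/K)$. In \S\ref{secinv} we define a map $\inv_K:H^1(G_K,\Qpbar/\mm)\to\Qp/\Zp$. Theorem \ref{introtrace} rests on our second main result.

\begin{theorem}\label{introdual}
There is an absolute constant $c$ with the following property. For every $p$, every finite extension $K/\Qp$, every finite $p$-primary $G_K$-module $T$ with Pontryagin dual $T^\vee$, and $i\in\{0,1\}$, the map
\[ H^i(G_K,T^\vee\otimes\mm)\longrightarrow\Hom\bigl(H^{1-i}(G_K,T\otimes\mm),\Qp/\Zp\bigr),\qquad x\mapsto\inv_K(x\cup-), \]
has kernel and cokernel killed by $p^c$.
\end{theorem}

Replacing $\mm$ by $o_{\Cp}$ changes the coefficients only by modules killed by $p$. What matters is that $c$ depends neither on $K$ nor on $T$, however ramified they are. This allows us to pass to infinite $T$, and hence to Banach representations.

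The proof is completed in \S\ref{secproof}. Its arithmetic input consists of Tate's estimates for the cyclotomic tower, whose constants become universal far enough up the tower, as in \cite{BC}. Bounds for the torsion of $H^i(G_K,o_{\Cp})$ appear in \cite{BSSW}. We have made no effort to optimize $c$.

\subsection{Applications of the duality theorem}
Let $\Lambda=\Zp\dcroc{\Gamma}$ and $o_M^*=\Hom_{\Zp}(o_M,\Zp)$. It is slightly more convenient to use the compact $\Lambda$-module $P_M=\Hom_{\Zp}(\mm_M,\Zp)$, which satisfies $pP_M\subset o_M^*\subset P_M$. The next result is proved in \S\ref{seciw}.

\begin{theorem}\label{introiw}
Let $M/K$ be any deeply ramified Galois extension. In the category of compact $\Lambda$-modules:
\begin{enumerate}
\item $P_M$ has projective dimension $1$, and $\Hom_\Lambda(P_M,\Lambda)=0$;
\item there is a $\Lambda$-linear map $\Ext^1_\Lambda(P_M,\Lambda)\to P_M$ whose kernel and cokernel are killed by $p^c$, with $c$ an absolute constant.
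\end{enumerate}
\end{theorem}

Here right modules are turned into left modules by $g\mapsto g^{-1}$. By \cite[Theorem 1.7.1]{AB}, the theorem applies to Perrin-Riou's module $o_L\dcroc{Z}^{\psi_q=0}$ for $L=\mathbb{Q}_{p^2}$. That module therefore has no nonzero continuous $\Lambda$-linear map to $\Lambda$, and it is isogenous to its adjoint.

We next consider a finite Galois extension $N/K$ with group $G$. Sen \cite{Sen69} and Ax \cite{Ax} proved that $H^1(G,o_N)$ is killed by a power of $p$ that does not depend on $N/K$. In \S\ref{secfinite} we obtain the corresponding statement in every positive degree.

\begin{theorem}\label{introfinite}
There is an absolute constant $c$ such that, for all $N/K$ and all $i\geq 1$:
\begin{enumerate}
\item if $i$ is odd, then $H^i(G,o_N)$ is killed by $p^{ci}$;
\item if $i$ is even, then there is a homomorphism $H^i(G,o_N)\to o_K/\Tr_{N/K}(o_N)$ whose kernel and cokernel are killed by $p^{ci}$.
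\end{enumerate}
\end{theorem}

So, up to these errors, every Galois group behaves as if it were cyclic.

Finally, we turn to $\Cp$ itself. A Banach representation $X$ of $G_K$ is an \emph{almost $\Cp$-representation} if $X/V\simeq\Cp^r/V'$ for some $r$ and some finite dimensional subrepresentations $V$ and $V'$. We write $B^*$ for the continuous $\Qp$-linear dual of a topological vector space $B$. The following is proved in \S\ref{secext}.

\begin{theorem}\label{introext}
Let $X$ be a Banach representation of $G_K$.
\begin{enumerate}
\item We have $\Hom_{G_K}(X,\Cp)=H^1(G_K,X\hot\Cp)^*$, and $\Ext^i_{G_K}(X,\Cp)=0$ for $i\geq 2$.
\item There is a natural surjection $\Ext^1_{G_K}(X,\Cp)\to\bigl((X\hot\Cp)^{G_K}\bigr)^*$. It is bijective if $X$ is an almost $\Cp$-representation.
\end{enumerate}
In particular, $\Ext^1_{G_K}(\Cp,\Cp)$ is the dual of the infinite dimensional Banach algebra $(\Cp\hot\Cp)^{G_K}$.
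\end{theorem}

By contrast, Fontaine \cite{Fon} proved that the $\Ext$ groups formed inside the category of almost $\Cp$-representations are finite dimensional. The comparison between the two categories, and the group $\Ext^1_{G_K}(\Cp,\Cp)$, are also considered by Colmez, Gilles, Li and Nizio\l{} \cite[Appendix A]{CGLN}. Our contribution here is the duality formula; we claim no priority for the fact that the two kinds of $\Ext$ groups differ.

\section{Discrete modules and Banach representations}

\subsection{Notation}\label{secnot}
All algebraic extensions of $\Qp$ are taken inside $\Qpbar$. For such an extension $M$ we write $o_M\supset\mm_M$ for its ring of integers and maximal ideal, and $G_M=\Gal(\Qpbar/M)$. If $N/\Qp$ is finite, $\dd_N$ is its different. The cyclotomic character is $\chi$.

Unadorned tensor products are over $\Zp$. We put $\TT=\Qp/\Zp$, and $A^\vee=\Hom_{\Zp}(A,\TT)$ for an abstract $\Zp$-module $A$. We set
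\[ J_M=M/\mm_M=\TT\otimes\mm_M\qquad\text{and}\qquad J=\Qpbar/\mm. \]
The letter $c$ denotes an absolute constant, which may increase from one occurrence to the next.

\begin{definition}
A module that depends on various data is \emph{negligible} if it is killed by $p^c$, with $c$ independent of the data. A map is a \emph{near-isomorphism} if its kernel and cokernel are negligible.
\end{definition}

Near-isomorphisms satisfy the two-out-of-three property and the four and five lemmas. They are stable under products and filtered colimits. If the kernel and cokernel of a morphism $f$ in an abelian category are killed by $p^c$, then there is a morphism $g$ with $fg=p^{2c}$ and $gf=p^{2c}$. Hence every additive functor preserves near-isomorphisms. We write $A\approx B$ if there is a near-isomorphism in one direction, and therefore in both.

We use the Ax--Sen--Tate theorem \cite{Ax} in the following form. If $N/\Qp$ is finite and $y\in\Cp$ satisfies $gy-y\in o_{\Cp}$ for all $g\in G_N$, then $y\in N+p^{-2}o_{\Cp}$.

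\subsection{Discrete modules}
Let $G$ be a profinite group, and let $\cD(G)$ be the category of discrete $p$-primary torsion $G$-modules. If $B$ is a divisible $p$-primary torsion group, then the module $\cC(G,B)$ of continuous functions is injective in $\cD(G)$. So a divisible $D\in\cD(G)$ has the standard injective resolution $\cC(G^{\bullet+1},D)$. It follows that
\begin{equation}\label{extfin}
\Ext^i_G(T,D)=H^i(G,\Hom(T,D))\qquad\text{for $T$ finite and $D$ divisible.}
\end{equation}
We regard $\phi\in\Ext^i_G(T,D)$ as a morphism $T\to D[i]$ in the derived category. It induces maps $\phi_*:H^j(G,T)\to H^{i+j}(G,D)$, which under \eqref{extfin} are cup products up to sign.

\begin{lemma}\label{baer}
If $D\in\cD(G)$ and $\Ext^2_G(T,D)=0$ for all finite $T$, then $D$ has injective dimension at most $1$.
\end{lemma}

\begin{proof}
Embed $D$ in an injective object, with quotient $Q$. Then $\Ext^1_G(T,Q)=0$ for finite $T$, so a map $A\to Q$ extends to $A'\supset A$ whenever $A'/A$ is finite. Every element of a discrete torsion module generates a finite submodule. By Zorn's lemma, $Q$ is injective.
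\end{proof}

\begin{lemma}\label{devissage}
Let $\alpha^i:E^i\to F^i$ be a morphism of contravariant cohomological functors on $\cD(G)$. Assume that these functors vanish for $i<0$ and take direct sums to products.
\begin{enumerate}
\item If $\alpha^i_T$ is an isomorphism for all $i$ and all finite $T$, then it is one for all $i$ and all $T$.
\item If $\alpha^0_T$ and $\alpha^1_T$ are near-isomorphisms for finite $T$, then they are near-isomorphisms for all $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypotheses extend to direct sums of finite modules. Given $T$, choose an exact sequence $0\to T'\to P\to T\to 0$ in which $P$ is such a sum. Compare
\[ E^{i-1}(P)\to E^{i-1}(T')\to E^i(T)\to E^i(P)\to E^i(T') \]
with the same sequence for $F$, and argue by induction on $i$. The four lemma, applied to the first four terms, shows that $\ker\alpha^i_T$ is zero (resp.\ negligible) for every $T$. This holds in particular for $T'$, so the last four terms give the same conclusion for the cokernel of $\alpha^i_T$.
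\end{proof}

\subsection{Banach representations}
A \emph{Banach representation} of $G$ is a $\Qp$-Banach space $X$ with a continuous linear action of $G$. It contains an open bounded $G$-stable $\Zp$-submodule $X^\circ$, and $X/X^\circ$ is a divisible object of $\cD(G)$.

\begin{lemma}\label{banach}
We have $\Ext^i_G(X,Y)=\Ext^i_G(X/X^\circ,Y/Y^\circ)[1/p]$ for all $i$.
\end{lemma}

\begin{proof}
Short exact sequences of $\Qp$-Banach spaces split, and $\Hom_G(X,\cC(G,Z))=\Hom(X,Z)$ for every Banach space $Z$. Thus $\cC(G^{\bullet+1},Y)$ is an injective resolution of $Y$. Its quotient by $\cC(G^{\bullet+1},Y^\circ)$ is the standard resolution of $Y/Y^\circ$. For every Banach representation $Z$, the lattice $Z^\circ$ is the Tate module of $Z/Z^\circ$. Hence $\Hom_G(X^\circ,Z^\circ)=\Hom_G(X/X^\circ,Z/Z^\circ)$, and the lemma follows on inverting $p$.
\end{proof}

Let $\Gamma=\Gal(M/K)$, let $X$ be a Banach representation of $\Gamma$, and let $W=X\hot\hM$ with the diagonal action. We always take $W^\circ$ to be the $p$-adic completion of $X^\circ\otimes\mm_M$. Then
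\begin{equation}\label{lattice}
W/W^\circ=(X/X^\circ)\otimes\mm_M\qquad\text{and}\qquad W^\circ/p^m=(X^\circ/p^m)\otimes\mm_M.
\end{equation}

\subsection{A review of deeply ramified fields}
We refer to \cite[\S 2]{CG} for deeply ramified extensions. We only need two of their properties: if $M$ is deeply ramified, then its valuation is not discrete, and $\Tr_{N/M}(\mm_N)=\mm_M$ for every finite extension $N/M$. The field $\Qpbar$ is deeply ramified. So is every infinitely ramified $p$-adic Lie extension of $K$, by \cite[Theorem 2.13]{CG}.

The following lemma is a standard consequence, and it is our reason for preferring $\mm$ to $\ob$.

\begin{lemma}\label{acyclic}
Let $M$ be deeply ramified and let $T\in\cD(G_M)$. Then $H^j(G_M,T\otimes\mm)=0$ for $j>0$. If $G_M$ acts trivially on $T$, then $(T\otimes\mm)^{G_M}=T\otimes\mm_M$.
\end{lemma}

\begin{proof}
Let $T$ be any $\Zp[G_M]$-module with open stabilizers, torsion or not, and let $j>0$. A class in $H^j(G_M,T\otimes\ob)$ is inflated from a finite quotient $\Gal(N/M)$. For $a\in o_N$, multiplication by $\Tr_{N/M}(a)$ on $(T\otimes\ob)^{G_N}$ is the sum of the conjugates of an additive endomorphism, so it kills that class. Hence $\mm_M$ kills $H^j(G_M,T\otimes\ob)$.

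Choose $\epsilon_k\in\mm_M$ whose valuations decrease strictly to $0$. Then $\mm=\bigcup_k\epsilon_k\ob$. So $T\otimes\mm$ is a colimit of copies of $T\otimes\ob$ along the maps $\epsilon_k/\epsilon_{k+1}\in\mm_M$, which proves the first claim. The second follows by applying the first to a free $\Zp$-resolution $0\to P_1\to P_0\to T\to 0$.
\end{proof}

\begin{corollary}\label{inflation}
Let $M/K$ be a deeply ramified Galois extension with group $\Gamma$, and let $T\in\cD(\Gamma)$. Inflation gives isomorphisms
\[ H^j(\Gamma,T\otimes\mm_M)=H^j(G_K,T\otimes\mm)\qquad\text{and}\qquad\Ext^j_\Gamma(T,J_M)=\Ext^j_{G_K}(T,J). \]
All these groups vanish for $j\geq 2$.
\end{corollary}

\begin{proof}
The first isomorphism follows from Lemma \ref{acyclic} and the Hochschild--Serre spectral sequence. By the same lemma, the $G_M$-invariants of an injective resolution of $J$ form an injective resolution of $J_M$. This gives the second isomorphism.

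The cyclotomic $\Zp$-extension of $K$ is deeply ramified and $\Zp$ has cohomological dimension $1$. Therefore $H^j(G_K,T\otimes\mm)=0$ for $j\geq 2$ and all $T\in\cD(G_K)$. For finite $T$ we have $\Hom(T,J)=T^\vee\otimes\mm$, since $\mm$ is flat over $\Zp$. By \eqref{extfin} and Lemma \ref{baer}, $J$ has injective dimension at most $1$.
\end{proof}

\section{The duality theorem}

\subsection{The cyclotomic tower}
Let $F=\Qp(\mu_{2p})$ and $F_n=\Qp(\mu_{2p^{n+1}})$, so that $[F_n:F]=p^n$. Let $F_\infty=\bigcup F_n$ and $R=o_{F_\infty}$. Let $\gamma$ be a topological generator of $\Gamma_F=\Gal(F_\infty/F)\simeq\Zp$. Define $t:F_\infty\to\Qp$ by
\[ t(x)=p^{-n}\Tr_{F_n/\Qp}(x)\qquad\text{for $x\in F_n$}. \]

Let $\zeta_n$ generate the group of $p$-power roots of unity in $F_n$. Put $Y_0=o_F$ and $Y_n=\bigoplus_{j=1}^{p-1}o_{F_{n-1}}\zeta_n^j$ for $n\geq 1$. For $n\geq 1$, the module $Y_n$ is the kernel of $\Tr_{F_n/F_{n-1}}$ on $o_{F_n}$. Hence $R=\bigoplus_{n\geq 0}Y_n$ is a Galois-stable decomposition which is orthogonal for the form $t(xy)$, and $t(R)\subset\Zp$.

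Let $\omega\subset R^\vee$ be the $R$-submodule of elements with open stabilizer in $\Gamma_F$.

\begin{lemma}\label{smoothdual}
The map $J_{F_\infty}\to\omega$ given by $x\mapsto[y\mapsto t(xy)]$ is an $R$-linear and $\Gamma_F$-equivariant near-isomorphism.
\end{lemma}

\begin{proof}
We may replace $J_{F_\infty}$ by its quotient $F_\infty/R=\bigoplus Y_n\otimes\TT$. We have $R^\vee=\prod Y_n^\vee$, and our map is the sum of maps $Y_n\otimes\TT\to Y_n^\vee$.

The different of $F_n/F$ is generated by $p^n$, and $\dd_F$ divides $p$. So the dual lattice of $o_{F_n}$ for the form $t(xy)$ lies between $o_{F_n}$ and $p^{-1}o_{F_n}$. It follows that $Y_n\otimes\TT\to Y_n^\vee$ is surjective, with kernel killed by $p$.

Now let $\lambda\in R^\vee$ be fixed by $\Gal(F_\infty/F_m)$. For $n>m$ and $y\in Y_n$ we have $p\lambda(y)=\lambda(\Tr_{F_n/F_{n-1}}y)=0$. Thus $p\lambda\in\bigoplus_{n\leq m}Y_n^\vee$, which is in the image.
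\end{proof}

We also need the following form of almost Galois descent.

\begin{lemma}\label{descent}
Let $H=G_{F_\infty}$, and let $W$ be an $\ob$-module with a semilinear action of $H$ whose stabilizers are open. The kernel and cokernel of $W^H\otimes_R\ob\to W$ are killed by $p$.
\end{lemma}

\begin{proof}
Let $N/F_\infty$ be a finite Galois extension. For large $n$ it comes from a Galois extension $N_n/F_n$ with the same group. The valuation of the different of $N_n/F_n$ tends to $0$ by \cite[\S 3.2]{Tate}, so we may fix $n$ such that this different divides $p$.

Let $(a_k)$ be an $o_{F_n}$-basis of $o_{N_n}$, and let $(b_k)$ be $p$ times the dual basis for the trace form. Then $b_k\in o_N$, and $\sum_ka_kh(b_k)=p\,\delta_{h,1}$ for $h\in\Gal(N/F_\infty)$. Writing $\Tr=\sum_hh$, we get
\[ pw=\sum_ka_k\Tr(b_kw)\qquad\text{for all $w\in W^{G_N}$}. \]
Since $N$ is arbitrary, this proves the claim about the cokernel.

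Suppose that $z=\sum_jw_j\otimes x_j$ is in the kernel, with $w_j\in W^H$ and $x_j\in o_N$. Applying the same formula to each $x_j$ gives $pz=\sum_k\Tr(b_k\sum_jx_jw_j)\otimes a_k=0$.
\end{proof}

\subsection{The invariant map}\label{secinv}
By Lemma \ref{acyclic}, for $T\in\cD(G_F)$ evaluation at $\gamma$ gives
\begin{equation}\label{coinv}
H^1(G_F,T\otimes\mm)=(T\otimes\mm)^H/(\gamma-1),\qquad\text{where $H=G_{F_\infty}$}.
\end{equation}
In particular $H^1(G_F,J)=J_{F_\infty}/(\gamma-1)$, and $t$ induces a map $\bar t:H^1(G_F,J)\to\TT$. This map is invariant under $\Gal(F/\Qp)$, because $t$ is Galois invariant and $F_\infty/\Qp$ is abelian.

\begin{definition}
For $K/\Qp$ finite, let $\inv_K=\bar t\circ\res_{F/\Qp}\circ\cores_{K/\Qp}:H^1(G_K,J)\to\TT$.
\end{definition}

By construction $\inv_N=\inv_K\circ\cores_{N/K}$ for every finite extension $N/K$.

Let $M/K$ be a deeply ramified Galois extension with group $\Gamma$. By Corollary \ref{inflation}, we may regard $\inv_K$ as a map on $H^1(\Gamma,J_M)$. The functor $-\otimes\mm_M$ is exact on $\cD(\Gamma)$. Hence, using the multiplication of $M$, every $\phi\in\Ext^i_\Gamma(T,J_M)$ gives a morphism
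\[ \phi^\sharp:T\otimes\mm_M\xrightarrow{\ \phi\otimes 1\ }J_M\otimes\mm_M[i]\longrightarrow J_M[i]. \]
We define
\[ \alpha^i_T:\Ext^i_\Gamma(T,J_M)\longrightarrow H^{1-i}(\Gamma,T\otimes\mm_M)^\vee,\qquad\phi\longmapsto\inv_K\circ\phi^\sharp_*. \]
This construction is natural for $T$ in the bounded derived category, so $\alpha$ is a morphism of cohomological functors. For finite $T$ it is, up to sign, $\inv_K$ of the cup product attached to the pairing $(T^\vee\otimes\mm_M)\times(T\otimes\mm_M)\to J_M$. The following result therefore contains Theorem \ref{introdual}.

\begin{theorem}\label{duality}
For every deeply ramified Galois extension $M/K$, every $T\in\cD(\Gamma)$ and every $i\in\mathbb{Z}$, the map $\alpha^i_T$ is a near-isomorphism. Its source and target vanish unless $i\in\{0,1\}$.
\end{theorem}

\subsection{Proof of the duality theorem}\label{secproof}
We begin with $K=F$ and $M=\Qpbar$. Let $\bar\alpha^i_T$ be defined like $\alpha^i_T$, with $\bar t$ in place of $\inv_F$.

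\begin{proposition}\label{degzero}
For $T\in\cD(G_F)$, the map $\bar\alpha^0_T$ is a near-isomorphism.
\end{proposition}

\begin{proof}
Let $D=(T\otimes\mm)^H$. Consider the maps
\begin{align*}
\Hom_{G_F}(T,J)=\Hom_{\ob,G_F}(T\otimes\ob,J)
&\longrightarrow\Hom_{\ob,G_F}(D\otimes_R\ob,J)=\Hom_{R,\Gamma_F}(D,J_{F_\infty})\\
&\longrightarrow\Hom_{R,\Gamma_F}(D,\omega).
\end{align*}
The first arrow is induced by $D\otimes_R\ob\to T\otimes\mm\to T\otimes\ob$. It is a near-isomorphism by Lemma \ref{descent} and because $p$ kills $\ob/\mm$. The second arrow is a near-isomorphism by Lemma \ref{smoothdual}.

Evaluation at $1$ identifies $\Hom_R(D,R^\vee)$ with $D^\vee$. The elements of $D$ have open stabilizers, so every equivariant map $D\to R^\vee$ takes its values in $\omega$. The last group above is therefore $(D/(\gamma-1))^\vee$, which is $H^1(G_F,T\otimes\mm)^\vee$ by \eqref{coinv}. The composite sends $\phi$ to $t\circ\phi^\sharp|_D$, so it equals $\bar\alpha^0_T$.
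\end{proof}

\begin{proposition}\label{degone}
For finite $T\in\cD(G_F)$, the map $\bar\alpha^1_T$ is a near-isomorphism.
\end{proposition}

\begin{proof}
Let $B=H^1(G_F,T^\vee\otimes\mm)=\Ext^1_{G_F}(T,J)$. By Proposition \ref{degzero}, the map
\[ \bar\alpha^0_{T^\vee}:H^0(G_F,T\otimes\mm)\longrightarrow B^\vee \]
is a near-isomorphism. Its source is countable, since $J$ is countable. So $p^cB^\vee$ is a countable compact group, and it is finite by Baire's theorem. It is dual to $p^cB$, which is therefore finite too.

The map $p^c:B\to p^cB$ is a near-isomorphism onto a finite group. Hence the map $B\to B^{\vee\vee}$ to the abstract double dual is a near-isomorphism. By the symmetry of the cup product, $\bar\alpha^1_T$ is, up to sign, the composite of this map with $(\bar\alpha^0_{T^\vee})^\vee$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{duality}]
Corollary \ref{inflation} gives the vanishing statement and reduces us to the case $M=\Qpbar$. By Lemma \ref{devissage}(2), we may also assume that $T$ is finite.

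Suppose first that $K=\Qp$. The order of $\Delta=\Gal(F/\Qp)$ is $p-1$ or $2$, so it divides $p$ in $\Zp$. Consequently the maps
\[ \res:H^j(G_{\Qp},A)\to H^j(G_F,A)^\Delta\qquad\text{and}\qquad(B^\vee)^\Delta\to(B^\Delta)^\vee \]
are near-isomorphisms, for every $A\in\cD(G_{\Qp})$ and every $\Zp[\Delta]$-module $B$. By Propositions \ref{degzero} and \ref{degone}, $\bar\alpha^i_T$ is a near-isomorphism. It is $\Delta$-equivariant, so it induces a near-isomorphism on $\Delta$-invariants. Since $\alpha^i_T(x)(y)=\bar\alpha^i_T(\res x)(\res y)$, the theorem holds for $\Qp$.

For general $K$, let $\Ind$ denote induction from $G_K$ to $G_{\Qp}$. We have $(\Ind T)\otimes\mm=\Ind(T\otimes\mm)$ and $(\Ind T)^\vee=\Ind(T^\vee)$. Under Shapiro's isomorphisms, the cup product for $\Ind T$ is the corestriction of the cup product for $T$. As $\inv_K=\inv_{\Qp}\circ\cores_{K/\Qp}$, these isomorphisms identify $\alpha^i_T$ with $\alpha^i_{\Ind T}$. The constant found for $\Qp$ therefore works for every $K$.
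\end{proof}

\section{Normalized traces}\label{sectrace}

\subsection{Poincar\'e groups}
We call a profinite group $\Gamma$ a \emph{Poincar\'e group of dimension $d$} if it has $p$-cohomological dimension $d$ and the following holds. There are a character $\delta:\Gamma\to\Zp^\times$ and an isomorphism $e:H^d(\Gamma,\TT(\delta))\to\TT$ such that the cup product
\[ H^j(\Gamma,T^\vee(\delta))\times H^{d-j}(\Gamma,T)\longrightarrow\TT \]
is a perfect pairing of finite groups, for all $j$ and all finite $T\in\cD(\Gamma)$. An open subgroup is then a Poincar\'e group for the same $d$ and $\delta$, with $e\circ\cores$ in place of $e$.

By Tate's local duality, $G_K$ is a Poincar\'e group with $d=2$ and $\delta=\chi$. By theorems of Lazard and Serre, a compact $p$-adic Lie group with no element of order $p$ is a Poincar\'e group, with $d$ its dimension and $\delta=\det\Ad$; see \cite[V.2.5.8]{Laz}, \cite{Ser65} and \cite[Chapter III]{NSW}.

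\begin{lemma}\label{poincare}
If $\Gamma$ is a Poincar\'e group, then for all $S\in\cD(\Gamma)$ and all $j$, the map $\xi\mapsto e\circ\xi_*$ is an isomorphism $\Ext^j_\Gamma(S,\TT(\delta))\to H^{d-j}(\Gamma,S)^\vee$.
\end{lemma}

\begin{proof}
For finite $S$ this is the definition, by \eqref{extfin}. Now apply Lemma \ref{devissage}(1).
\end{proof}

\subsection{The trace class}
Let $M/K$ be a deeply ramified Galois extension whose group $\Gamma$ is a Poincar\'e group of dimension $d$.

\begin{definition}
The \emph{normalized trace} of $M$ is the unique class $\tr_M\in\Ext^{d-1}_\Gamma(J_M,\TT(\delta))$ such that $e\circ(\tr_M)_*=\inv_K$ on $H^1(\Gamma,J_M)$.
\end{definition}

This class exists and is unique by Lemma \ref{poincare}. Here is the integral form of Theorem \ref{introtrace}.

\begin{theorem}\label{inttrace}
For all $T\in\cD(\Gamma)$ and all $i\in\mathbb{Z}$, the map
\[ \Ext^i_\Gamma(T,J_M)\longrightarrow\Ext^{i+d-1}_\Gamma(T\otimes\mm_M,\TT(\delta)),\qquad\phi\longmapsto\tr_M\circ\phi^\sharp, \]
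is a near-isomorphism. Its source and target vanish unless $i\in\{0,1\}$.
\end{theorem}

\begin{proof}
Lemma \ref{poincare} identifies the target with $H^{1-i}(\Gamma,T\otimes\mm_M)^\vee$. It takes $\tr_M\circ\phi^\sharp$ to $e\circ(\tr_M)_*\circ\phi^\sharp_*=\alpha^i_T(\phi)$. The result now follows from Theorem \ref{duality}.
\end{proof}

The single class $\tr_M$ accounts for the traces at every finite level, with an error that does not grow along the tower.

\begin{corollary}\label{layers}
Let $U\subset\Gamma$ be an open subgroup and let $N=M^U$. The map $\mm_N\to\Ext^{d-1}_U(J_M,\TT(\delta))$ given by $a\mapsto\tr_M\circ a$ is a near-isomorphism.
\end{corollary}

\begin{proof}
Both $e$ and $\inv$ are compatible with corestriction. Hence the restriction of $\tr_M$ to $U$ is the normalized trace of $M/N$. Apply Theorem \ref{inttrace} to $M/N$, with $T=\TT$ and $i=0$. The group $\Hom_U(\TT,J_M)$ consists of the $U$-invariants in the maximal ideal of $o_{\hM}$, and these are $\mm_N$ by Ax--Sen--Tate.
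\end{proof}

\begin{proof}[Proof of Theorem \ref{introtrace}]
If $\Gamma$ is a Poincar\'e group, apply Theorem \ref{inttrace} to $T=X/X^\circ$ and invert $p$, using Lemma \ref{banach} and \eqref{lattice}.

It remains to treat case (a) when $\Gamma$ has elements of order $p$. Choose an open normal subgroup $U$ without such elements, and let $N=M^U$. By restriction and corestriction, $\Ext^j_\Gamma(X,Y)=\Ext^j_U(X,Y)^{\Gamma/U}$ for Banach representations $X$ and $Y$. The map $\inv_N$ is $\Gamma/U$-invariant, because it factors through corestriction to $K$.

The map $e$ is also $\Gamma/U$-invariant. Indeed, $H^d(U,\TT(\delta))$ is a quotient of $H^d(U,\Qp(\delta))$. Lazard's comparison with Lie algebra cohomology \cite[V.2.4.10]{Laz} identifies the latter with $\bigwedge^d\mathrm{Lie}(\Gamma)^*\otimes\delta$, on which $\Gamma$ acts trivially.

So the normalized trace of $M/N$ is $\Gamma/U$-invariant, and it defines a class for $\Gamma$ after inverting $p$. The isomorphism for $\Gamma$ is obtained from the one for $U$ by taking invariants.
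\end{proof}

\begin{example}
Taking $X=\Qp$ and $i=0$, we see that $\tr_M$ is a basis of the $K$-vector space $\Ext^{d-1}_\Gamma(\hM,\Qp(\delta))$. Any nonzero element of this space is therefore a $K^\times$-multiple of $\tr_M$.

If $\Gamma=\Zp$, this applies to Tate's trace $\hM\to K$ followed by $\Tr_{K/\Qp}$. If $M=\Qpbar$, it applies to the fundamental exact sequence, which does not split because $(\mathbf{B}_{\mathrm{cris}}^+)^{\varphi=p}$ has no nonzero $G_K$-invariants.
\end{example}

\section{Consequences of the duality theorem}

\subsection{The dual of the ring of integers}\label{seciw}
Let $M/K$ be a deeply ramified Galois extension with group $\Gamma$. Pontryagin duality is an anti-equivalence between $\cD(\Gamma)$ and the category of compact $\Lambda$-modules. It takes $J_M$ to $P_M$ and $\cC(\Gamma,\TT)$ to $\Lambda$.

\begin{proof}[Proof of Theorem \ref{introiw}]
By Corollary \ref{inflation}, $P_M$ has projective dimension at most $1$. Let $T=\cC(\Gamma,\TT)$, with $\Gamma$ acting by left translation. Theorem \ref{duality} gives near-isomorphisms
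\[ \Ext^i_\Lambda(P_M,\Lambda)=\Ext^i_\Gamma(T,J_M)\longrightarrow H^{1-i}(\Gamma,\cC(\Gamma,J_M))^\vee. \]
By naturality they commute with the action of $\Lambda$ by right translation on $T$.

The module $\cC(\Gamma,J_M)$ is coinduced, so its $H^1$ is zero. Hence $\Hom_\Lambda(P_M,\Lambda)$ is negligible. It is also torsion-free, so it is zero. In particular the nonzero module $P_M$ is not a summand of a product of copies of $\Lambda$, so it is not projective. This proves (1).

The invariants of $\cC(\Gamma,J_M)$ are the functions $g\mapsto g(x)$ with $x\in J_M$, and right translation acts on them through the Galois action on $x$. For $i=1$ the target is therefore $J_M^\vee=P_M$, which proves (2).
\end{proof}

\subsection{The cohomology of finite extensions}\label{secfinite}
For $N/\Qp$ finite, the trace form identifies $o_N^\vee$ with $N/\dd_N^{-1}$. Define
\[ \rho_N:H^1(G_N,J)\longrightarrow o_N^\vee=N/\dd_N^{-1},\qquad\rho_N(u)(x)=\inv_N(xu). \]

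\begin{lemma}\label{tworows}
The maps $J_N\to H^0(G_N,J)$ and $\rho_N$ are near-isomorphisms. If $N/K$ is Galois, then they are $\Gal(N/K)$-equivariant, and $\rho_N\circ\res_{N/K}=\Tr_{N/K}^\vee\circ\rho_K$.
\end{lemma}

\begin{proof}
By Ax--Sen--Tate, the first map is a near-isomorphism, and so are the maps $\mm_N/p^m\to H^0(G_N,\mm/p^m)$. Up to sign, the composite of $\rho_N$ with $o_N^\vee\to\mm_N^\vee$ is the colimit over $m$ of
\[ H^1(G_N,p^{-m}\mm/\mm)\longrightarrow H^0(G_N,\mm/p^m)^\vee\longrightarrow(\mm_N/p^m)^\vee, \]
where the first arrow is $\alpha^1_{\mathbb{Z}/p^m}$. Hence $\rho_N$ is a near-isomorphism by Theorem \ref{duality}. The remaining claims follow from $\inv_N=\inv_K\circ\cores_{N/K}$ and the projection formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introfinite}]
Every fractional ideal $\mathfrak{a}$ of $N$ is near-isomorphic to $o_N$ as a $G$-module, by multiplication by a power of $p$. As $N$ is cohomologically trivial, we get
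\begin{equation}\label{shift}
H^j(G,N/\mathfrak{a})\approx H^{j+1}(G,o_N)\qquad\text{for $j\geq 1$}.
\end{equation}
Moreover $H^1(G,o_N)=(N/o_N)^G/(K/o_K)$ is negligible, by Ax--Sen--Tate. This is the case $i=1$.

Let $E^j=H^j(G_N,J)$. By Corollary \ref{inflation}, both $E^j$ and $H^j(G_K,J)$ vanish for $j\geq 2$. The Hochschild--Serre spectral sequence thus gives isomorphisms $H^j(G,E^1)\simeq H^{j+2}(G,E^0)$ for $j\geq 1$, and an exact sequence
\[ 0\to H^1(G,E^0)\to H^1(G_K,J)\xrightarrow{\ \res\ }(E^1)^G\to H^2(G,E^0)\to 0. \]
By Lemma \ref{tworows} and \eqref{shift}, the isomorphisms give
\begin{equation}\label{period}
H^{i+2}(G,o_N)\approx H^i(G,o_N)\qquad\text{for $i\geq 2$},
\end{equation}
with a constant that does not depend on $i$.

Likewise, the exact sequence shows that $H^2(G,o_N)$ and $H^3(G,o_N)$ are near-isomorphic to the kernel and the cokernel of
\[ \Tr_{N/K}^\vee:K/\dd_K^{-1}\longrightarrow(N/\dd_N^{-1})^G. \]
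The kernel is the dual of the finite group $o_K/\Tr_{N/K}(o_N)$, so it is isomorphic to that group. The map is induced by the inclusion $K\subset N$, so its cokernel is $H^1(G,\dd_N^{-1})$, which is negligible. This settles $i=2$ and $i=3$. The other cases follow by composing fewer than $i$ of the near-isomorphisms \eqref{period}.
\end{proof}

\subsection{Extensions by $\Cp$}\label{secext}
We first translate Theorem \ref{duality} into a statement about continuous cohomology. The cohomology groups of a Banach representation carry their subquotient topology.

\begin{proposition}\label{bandual}
Let $M/K$ be a deeply ramified Galois extension with group $\Gamma$. Let $X$ be a Banach representation of $\Gamma$ and let $W=X\hot\hM$.
\begin{enumerate}
\item We have $H^2(\Gamma,W)=0$, and $\Ext^i_\Gamma(X,\hM)=0$ for $i\geq 2$.
\item We have $\Hom_\Gamma(X,\hM)=H^1(\Gamma,W)^*$.
\item There is a natural surjection $\Ext^1_\Gamma(X,\hM)\to(W^\Gamma)^*$, which is bijective if $H^1(\Gamma,W)$ is finite dimensional.
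\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{lattice} and Corollary \ref{inflation}, $H^2(\Gamma,W^\circ/p^m)=0$ for all $m$. So the transition maps of the system $H^1(\Gamma,W^\circ/p^m)$ are surjective, and $H^2(\Gamma,W^\circ)=0$. The rest of (1) follows from Lemma \ref{banach} and Corollary \ref{inflation}.

Let $(A^\bullet,\partial)$ be the complex of Banach spaces $A^j=\cC(\Gamma^j,W)$ that computes $H^\bullet(\Gamma,W)$. We have $\cC(\Gamma^j,W/W^\circ)^\vee[1/p]=(A^j)^*$. By Theorem \ref{duality} and Lemma \ref{banach}, $\Ext^{1-j}_\Gamma(X,\hM)$ is therefore the homology of the dual complex at $(A^j)^*$.

By the Hahn--Banach theorem, this homology maps onto $H^j(\Gamma,W)^*$. The map is injective if $\partial A^j$ is closed. Indeed, by the open mapping theorem a continuous linear form that vanishes on the $j$-cocycles then factors continuously through $\partial A^j$, and it extends to $A^{j+1}$.

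Now $\partial A^1$ is closed by (1), which proves (2). If $H^1(\Gamma,W)$ is finite dimensional, then $\partial A^0$ is the continuous image of a Banach space and has finite codimension in the Banach space of $1$-cocycles. It is therefore closed, which proves (3).
\end{proof}

To apply (3) to $X=\Cp$, we need a version modulo $p^m$ of Fontaine's theorem that $\End_{G_K}(\Cp)=K$. The idea of testing an endomorphism on additive characters comes from \cite{Fon,Fou2}; compare also \cite[\S 5.1]{AB}.

\begin{lemma}\label{endo}
There is an absolute constant $c$ such that $p^c\End_{G_K}(\ob/p^m)$ is finite for all $m\geq 1$.
\end{lemma}

\begin{proof}
Let $f\in\End_{G_K}(\ob/p^m)$. By Ax--Sen--Tate, $p^2f(1)$ lies in the finite group $o_K/p^m$. It is therefore enough to show that $p^c(f(a)-af(1))=0$ for all $a\in\ob$. Fix $a$, and fix a finite Galois extension $N/\Qp$, of degree $n$, that contains $K$ and $a$. Write $\Tr=\Tr_{N/\Qp}$.

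\emph{Step 1: additive characters.} Let $\chi_N:G_N\to o_N^\times$ be a Lubin--Tate character. For $s\in N$, let $\eta_s=\Tr(s\log\chi_N)$, which is a homomorphism $G_N\to\Qp$.

By Tate's theorem \cite[Chapter III, Appendix]{Ser68}, the class of $\log\sigma\chi_N$ in $H^1(G_N,\Cp)$ vanishes for every $\sigma\neq 1$ in $\Gal(N/\Qp)$. The classes of unramified homomorphisms vanish too, and $\eta_1-\log\chi$ is unramified. Hence
\begin{equation}\label{senmap}
\eta_s=s\log\chi\qquad\text{in $H^1(G_N,\Cp)$}.
\end{equation}

\emph{Step 2: the choice of $s$.} Let $\cL=\log o_N^\times=\log(1+\mm_N)$. The logarithm maps $1+p^2o_N$ onto $p^2o_N$, so $[\cL:p^2o_N]\leq p^{2n}$. It follows that $[\cL+a\cL:p^2o_N]\leq p^{4n}$. Since $[p^{-3}o_N:p^2o_N]=p^{5n}$, the lattice $\cL+a\cL$ does not contain $p^{-3}o_N$. Passing to dual lattices, we find $s\in N$ such that
\[ \Tr(s\cL)\subset\Zp,\qquad\Tr(as\cL)\subset\Zp,\qquad s\notin p^3\dd_N^{-1}. \]
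In particular $\eta_s$ and $\eta_{as}$ take their values in $\Zp$.

\emph{Step 3: applying $f$.} By \eqref{senmap}, the cocycle $\kappa=\eta_{as}-a\eta_s$ is a coboundary in $\Cp$. By Ax--Sen--Tate, $p^2\kappa$ is a coboundary in $o_{\Cp}$. Since $f$ is $\Zp$-linear, we have
\[ f(1)\kappa-f\circ\kappa=(f(a)-af(1))\,\eta_s \]
as cocycles with values in $\ob/p^m$. So $p^2$ kills the class of the right hand side.

The element $f(a)-af(1)$ is fixed by $G_N$. By Ax--Sen--Tate again, $p^2(f(a)-af(1))$ is the image of some $z\in o_N$. Then the class of $z\eta_s$ lies in $p^mH^1(G_N,o_{\Cp})$.

\emph{Step 4: bounding $z$.} Let $b\in o_N$ and $x=\Tr(p^{-m}bzs)$. By Step 3 and \eqref{senmap}, the class $p^{-m}bzs\log\chi$ comes from $H^1(G_N,o_{\Cp})$. Its corestriction $x\log\chi$ therefore comes from $H^1(G_{\Qp},o_{\Cp})$.

Hence $px\log\chi$ maps to $0$ in $H^1(G_{\Qp},J)$. Applying $\inv_{\Qp}$, we get $px\cdot t(1)\log\chi(\gamma)\in\Zp$. As $t(1)\log\chi(\gamma)$ divides $p^3$, this gives $x\in p^{-4}\Zp$.

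This holds for all $b$, so $zs\in p^{m-4}\dd_N^{-1}$. Since $s\notin p^3\dd_N^{-1}$, we get $z\in p^{m-7}o_N$. Thus $p^9(f(a)-af(1))=0$.
\end{proof}

\begin{proposition}\label{finiteH1}
If $X$ is an almost $\Cp$-representation of $G_K$, then $H^1(G_K,X\hot\Cp)$ is finite dimensional.
\end{proposition}

\begin{proof}
Suppose first that $X=\Cp$, with $X^\circ=o_{\Cp}$, and let $W=X\hot\Cp$. By Theorem \ref{duality} and \eqref{lattice},
\[ H^1(G_K,W^\circ/p^m)^\vee\approx\Hom_{G_K}(\ob/p^m,J)\approx\End_{G_K}(\ob/p^m). \]
By Lemma \ref{endo}, we can fix $c$ such that $p^cH^1(G_K,W^\circ/p^m)$ is finite for all $m$.

Take $m=c+1$, and let $Z$ be the module of continuous $1$-cocycles with values in $W^\circ$. The group $H^1(G_K,W^\circ)/p^m$ injects into $H^1(G_K,W^\circ/p^m)$. So there are $z_1,\dots,z_r\in Z$ such that
\[ p^cZ\subset\textstyle\sum_k\Zp z_k+\partial W^\circ+p\cdot p^cZ. \]
Iterating this inclusion and using the completeness of $W^\circ$, we get $p^cZ\subset\sum_k\Zp z_k+\partial W^\circ$. Hence the $z_k$ span $H^1(G_K,W)$.

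In general, write $X/V\simeq\Cp^r/V'$. The functor $H^1(G_K,-\hot\Cp)$ is right exact, by Proposition \ref{bandual}(1). Its value on $\Cp^r$ is finite dimensional by the above, and its value on $V$ is finite dimensional by Sen theory \cite{Sen80}. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introext}]
Parts (1) and (2) follow from Propositions \ref{bandual} and \ref{finiteH1}. For every finite Galois extension $N/K$, the algebra $(\Cp\hot\Cp)^{G_K}$ contains $(N\otimes_{\Qp}N)^{G_K}$. By Galois descent, the latter has dimension $[N:\Qp]$ over $K$. So $(\Cp\hot\Cp)^{G_K}$ is infinite dimensional.
\end{proof}

\begin{thebibliography}{BSSW}

\bibitem[ALB]{ALB} J.~Ansch\"utz and A.-C.~Le Bras, \emph{A Fourier transform for Banach--Colmez spaces}, arXiv:2111.11116.

\bibitem[AB]{AB} K.~Ardakov and L.~Berger, \emph{Bounded functions on the character variety}, with an appendix by D.~Cri\c{s}an and J.~Yang, arXiv:2301.13650.

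\bibitem[Ax]{Ax} J.~Ax, \emph{Zeros of polynomials over local fields: the Galois action}, J. Algebra \textbf{15} (1970), 417--428.

\bibitem[BSSW]{BSSW} T.~Barthel, T.~Schlank, N.~Stapleton and J.~Weinstein, \emph{On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.

\bibitem[BC]{BC} L.~Berger and P.~Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque \textbf{319} (2008), 303--337.

\bibitem[BSS]{BSS} L.~Berger, J.~Sprang and R.~Steingart, \emph{Bounded functions on the character variety for quadratic extensions of $\Qp$}, arXiv:2611.21796.

\bibitem[CG]{CG} J.~Coates and R.~Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. \textbf{124} (1996), 129--174.

\bibitem[CGLN]{CGLN} P.~Colmez, S.~Gilles, Z.~Li and W.~Nizio\l, \emph{$C_{\mathrm{st}}$-conjecture for compactly supported pro-\'etale cohomology}, arXiv:2611.11589.

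\bibitem[Col]{Col} U.~A.~Colovi\'c, \emph{On the ring of bounded functions on the character variety}, arXiv:2611.25162.

\bibitem[Fon]{Fon} J.-M.~Fontaine, \emph{Presque $C_p$-repr\'esentations}, Doc. Math., Extra Volume Kato (2003), 285--385.

\bibitem[Fou1]{Fou1} L.~Fourquaux, \emph{Logarithme de Perrin-Riou pour des extensions associ\'ees \`a un groupe de Lubin--Tate}, thesis, Universit\'e Paris 6, 2005.

\bibitem[Fou2]{Fou2} L.~Fourquaux, \emph{Applications $\Qp$-lin\'eaires, continues et Galois-\'equivariantes de $\Cp$ dans lui-m\^eme}, J. Number Theory \textbf{129} (2009), 1246--1255.

\bibitem[Koh]{Koh} J.~Kohlhaase, \emph{Smooth duality in natural characteristic}, Adv. Math. \textbf{317} (2017), 1--49.

\bibitem[Laz]{Laz} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

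\bibitem[Sen69]{Sen69} S.~Sen, \emph{On automorphisms of local fields}, Ann. of Math. \textbf{90} (1969), 33--46.

\bibitem[Sen80]{Sen80} S.~Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. \textbf{62} (1980), 89--116.

\bibitem[Ser65]{Ser65} J.-P.~Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology \textbf{3} (1965), 413--420.

\bibitem[Ser68]{Ser68} J.-P.~Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Tate]{Tate} J.~Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 158--183.

\end{thebibliography}

\end{document}
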